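\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\h}{\mathscr H}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\loc}{loc}

\begin{document}
\title[Quasiconformal embeddings of metric surfaces]{Harmonic coordinates and quasiconformal embeddings of metric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orientable metric surface of locally finite area is quasiconformally equivalent to a surface in $\R^3$, with the same universal constants as in the Rajala--Romney theorem for reciprocal surfaces. The image may be given its intrinsic metric. Thus every metric surface without boundary is quasiconformally equivalent to a length surface, which solves a problem of Ntalampekos. The main step is to show that every metric surface has harmonic coordinates and that these form a Lipschitz atlas. We also classify tori of finite area in $\R^3$ up to conformal maps, by convex solutions of a Monge--Amp\`ere equation.
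\end{abstract}
\maketitle

\section{Introduction}

A \textit{metric surface} is a metric space that is homeomorphic to a connected $2$-manifold without boundary and has locally finite Hausdorff $2$-measure $\h^2$. A homeomorphism between metric surfaces is \textit{quasiconformal} if it changes the modulus of every curve family by at most a fixed factor, and \textit{conformal} if it preserves modulus. Rajala \cite{Raj} determined which metric planes are quasiconformally equivalent to planar domains and called them \textit{reciprocal}; Ikonen \cite{Iko} treated arbitrary topology. Many surfaces are not reciprocal. One can collapse a disk in the plane to a point, or scale the Euclidean metric by a suitable weight that vanishes on a non-removable Cantor set \cite{IR}.

Is there a concrete class of surfaces that represents every quasiconformal type? We show that surfaces in Euclidean space do.

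\begin{theorem}\label{theorem:main}
Let $X$ be a metric surface. Let $N=3$ if $X$ is orientable and $N=4$ otherwise. There exists a topological embedding $f\colon X\to\R^N$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item The set $f(X)$ is a metric surface both with the Euclidean metric and with the induced length metric. The two metrics give the same topology and the same modulus.
\item For every curve family $\Gamma$ in $X$ we have
$$\frac2\pi\Mod\Gamma\leq\Mod f(\Gamma)\leq\frac4\pi\Mod\Gamma.$$
\end{enumerate}
\end{theorem}

Ntalampekos \cite[Problem 6.4]{N25} asked for a proof that every metric surface is quasiconformally equivalent to a length space of locally finite area. Theorem \ref{theorem:main} provides one; we do not treat surfaces with boundary. The length metric of $X$ itself is of no use here, since it may be infinite or fail to have locally finite area \cite{NR2}.

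For Riemannian $X$, conformal embeddings in $\R^3$ were constructed by Garsia \cite{Gar} and R\"uedy \cite{Rue}. For reciprocal planes, Romney \cite{Rom} obtained the constants in (ii) for maps into $\R^2$, where they are optimal. For general surfaces, the strongest earlier result is the theorem of Ntalampekos--Romney \cite{NR2}, preceded by \cite{MW,NR1} for length surfaces. It gives a monotone map $h$ from a smooth surface $M$ onto $X$ with $\Mod\Gamma\leq\frac4\pi\Mod h(\Gamma)$. This map need not be injective, and it satisfies no reverse inequality unless $X$ is reciprocal.

The map $h$ is our starting point. The \textit{energy} of a function $\varphi$ on $X$ is the Dirichlet integral of $\varphi\circ h$. Let $\A$ be the class of functions that are locally uniform limits of Lipschitz functions with locally bounded energy, and call a function \textit{harmonic} if it locally minimizes energy in $\A$. Precise definitions are in Sections \ref{section:param} and \ref{section:harmonic}. In general the pull-back of a harmonic function is not harmonic on $M$, because too few functions on $M$ come from $X$.

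\begin{theorem}\label{theorem:coordinates}
Every metric surface $X$ has an atlas of charts $\Phi$, each a homeomorphism onto a round disk, with the following properties.
\begin{enumerate}[\upshape(i)]
\item The components of $\Phi$ are harmonic, and every harmonic function on an open subset of the chart is a locally Lipschitz function of $\Phi$. In particular, the transition maps are locally bi-Lipschitz.
\item Every compactly supported function in $\A$ is a limit, uniformly and in energy, of compactly supported functions that are locally Lipschitz in these charts.
\item In each chart the energy of a Lipschitz function $\varphi$ of $\Phi$ is $\int\sigma\nabla\varphi\cdot\nabla\varphi$, where $\sigma=\cof D^2\psi$ for a convex function $\psi\in W^{2,1}_{\loc}$ with $\det D^2\psi=1$ a.e.
\end{enumerate}
\end{theorem}

No doubling condition or Poincar\'e inequality is assumed. The Monge--Amp\`ere measure of $\psi$ may have a singular part, and this is what makes room for non-reciprocal surfaces. For tori the function $\psi$ is a complete invariant.

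\begin{theorem}\label{theorem:tori}
The conformal classes of topological tori of finite area in $\R^3$ correspond bijectively to the convex functions $\psi\in W^{2,1}_{\loc}(\R^2)$ such that $D^2\psi$ is $\Z^2$-periodic and $\det D^2\psi=1$ a.e., taken up to addition of affine functions and precomposition with $GL_2(\Z)\ltimes\R^2$.
\end{theorem}

Quadratic functions $\psi$ give the classical moduli space of flat tori. By Theorem \ref{theorem:main}, every metric torus is within dilatation $\pi/2$ of a class on this list. A related correspondence, between finitely connected domains and solutions of $\det D^2\psi=1$ with finitely many singular points, is due to G\'alvez--Mart\'inez--Mira \cite{GMM}.

A compact set $E\subset\C$ is \textit{$S$-removable} if all conformal embeddings of its complement are M\"obius maps. By \cite[Theorem 1.3]{N24}, which prompted this work, this holds precisely when each homeomorphism from $\C$ onto a metric surface that is quasiconformal off $E$ is quasiconformal. Planar targets do not suffice in that result. Composing with the map of Theorem \ref{theorem:main} shows that one more dimension does.

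\begin{corollary}
A compact set $E\subset\C$ is $S$-removable if and only if every embedding $\C\to\R^3$ that has image of locally finite area and is quasiconformal off $E$ is quasiconformal.
\end{corollary}

The core of the paper is Theorem \ref{theorem:coordinates}. We construct a conjugate $u^*$, possibly discontinuous, for every harmonic function $u$, and we show that the map $(u,u^*)$ keeps distinct points apart wherever it has multiplicity one. If a pair of harmonic functions $\Phi$ identified two points, then so would $(u,u^*)$ for some linear combination $u=e\cdot\Phi$. Adding a small multiple of a third harmonic function to $u$ gives the Lipschitz estimate. Testing a harmonic map through its linear combinations and their conjugates is a classical idea; see Clunie--Sheil-Small \cite{CS} and, for periodic uniformly elliptic equations, Alessandrini--Nesi \cite{AN}. Theorem \ref{theorem:main} then follows by a corrugation scheme modeled on that of Nash and Kuiper \cite{Nash,Kui}.

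\section{Parametrizations and modulus}\label{section:param}

For a curve family $\Gamma$ in a metric surface, $\Mod\Gamma$ is the infimum of $\int\rho^2\,d\h^2$ over Borel functions $\rho\geq0$ with $\int_\gamma\rho\,ds\geq1$ for all rectifiable $\gamma\in\Gamma$. We refer to \cite{HKST} for modulus, weak upper gradients, Fuglede's lemma, and the spaces $N^{1,2}$.

\subsection{Level curves}\label{section:level}
Let $f\in W^{1,2}(\C)$ be continuous with compact support. The following facts come from the coarea formula \cite{MSZ} and the structure of planar sets of finite perimeter \cite[Corollary 1]{ACMM}.

For a.e.\ $\tau$ the set $\Sigma_\tau=f^{-1}(\tau)$ has finite length. It contains countably many rectifiable Jordan curves that cover it up to length zero and overlap in length zero. We call them the \textit{level curves} of $f$ at height $\tau$. Each can be oriented so that its tangent and $\nabla f$ form a positive orthogonal basis $\h^1$-a.e. If $\tau>0$, every connected subset of $\{f>\tau\}$ is surrounded by a level curve. For Borel $1$-forms $\omega\in L^2$ we have
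\begin{equation}\label{eq:coarea}
\int\omega\wedge df=\int_\R\int_{\Sigma_\tau}\omega\,d\tau.
\end{equation}
A given set of area zero meets a.e.\ $\Sigma_\tau$ in length zero, and a given $L^2$ function is integrable on a.e.\ $\Sigma_\tau$. Hence, for a.e.\ $\tau$, a given continuous Sobolev map is absolutely continuous, with the expected derivative, on every rectifiable arc in $\Sigma_\tau$.

If $\C\setminus\Sigma_\tau$ has exactly two components, then there is exactly one level curve. Indeed, $\Sigma_\tau$ has no interior, and two distinct Jordan curves divide the plane into at least three components.

\subsection{Parametrizations}
Let $M$ be a smooth surface with a conformal structure. We compute in conformal coordinates on $M$. A continuous map $h\in N^{1,2}_{\loc}(M,X)$ has at a.e.\ point $z$ an approximate metric derivative. This is the seminorm
$$N_z(v)=\sup_i|\nabla(d(x_i,h))(z)\cdot v|,$$
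where $\{x_i\}$ is dense in $X$. Let $L(z)$ and $l(z)$ be its maximum and minimum on the unit circle, and let $J(z)=\pi/|\{N_z\leq1\}|$. Then $L$ is the minimal weak upper gradient of $h$. Almost all of $M$ is covered by compact sets $G_j$ on which $h$ is Lipschitz and
$$d(h(z'),h(z))=N_z(z'-z)+o(|z'-z|)\quad\text{as $z'\to z$ in $G_j$};$$
see \cite[Section 4]{LW}. On these sets the area formula holds with Jacobian $J$ \cite{Kir}.

We call $h$ a \textit{parametrization} if it is also surjective, proper, and cell-like, and $L^2\leq KJ$ a.e.\ for some constant $K$. It is \textit{conformal} if $L=l$ a.e. Under a parametrization, preimages of connected sets are connected. If $V\subset X$ is a \textit{disk}, that is, an open set homeomorphic to $\C$, then so is $h^{-1}(V)$, and $h$ has degree $\pm1$ there \cite[Section 25]{Dav}. We then identify $h^{-1}(V)$ conformally with a planar domain and orient $V$ so that the degree is $1$.

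Each non-degenerate fiber of $h$ meets one of countably many segments on which $h$ is absolutely continuous. So the image of these fibers has area zero, and $J=0$ a.e.\ on their union. Thus there is a Borel set $\Omega\subset\bigcup_jG_j$, equal to $\{L>0\}$ up to a null set, on which $J>0$ and each point is a whole fiber. The area formula gives
\begin{equation}\label{eq:area}
h_*(J\,dA)=\h^2|_{h(\Omega)}.
\end{equation}

Every metric surface has a parametrization, by \cite[Theorem 1.3]{NR2} and \cite[Theorem 1.4]{NR1}. By \cite[Lemmas 2.1 and 2.2]{Rom}, each norm on $\R^2$ determines a unique conformal structure that minimizes $L/l$, and in that structure
\begin{equation}\label{eq:normal}
\frac\pi4L^2\leq J\leq\frac\pi2l^2.
\end{equation}
These structures form a measurable field of bounded dilatation on $\Omega$. Changing the conformal structure of $M$ by the measurable Riemann mapping theorem, we obtain a parametrization that satisfies \eqref{eq:normal} a.e. We fix such a parametrization of $X$. If $X\subset\R^N$, it is conformal.

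The next lemma is due to Meier--Rajala \cite{MR}. We include a short proof along their lines.

\begin{lemma}\label{lemma:singular}
For any parametrization $h$, almost every curve in $X$ has length zero outside $h(\Omega)$.
\end{lemma}
\begin{proof}
The measure $m=h_*(L^2dA)$ is concentrated on $h(\Omega)$, so $m(B(x,r))=o(r^2)$ for $\h^2$-a.e.\ $x\notin h(\Omega)$ \cite[2.10.19]{Fed}. Almost every curve has length zero in a given null set. So it suffices to show that if $\gamma$ is parametrized by arclength, then $m(B(\gamma(t),r))\geq r^2/2$ for a.e.\ $t$ and all small $r$.

By \cite{Kir}, for a.e.\ $t$ there is $\delta>0$ with $d(\gamma(t-a),\gamma(t+b))\geq(a+b)/2$ for $a,b\in[0,\delta]$. Let $x=\gamma(t)$, and take a disk around $x$ that omits $\gamma(t\pm\delta)$. For a.e.\ small $s$, the set $\{d(x,h)=s\}$ contains a level curve $C$ that surrounds $h^{-1}(x)$. The connected sets $h^{-1}(\gamma([t-\delta,t]))$ and $h^{-1}(\gamma([t,t+\delta]))$ both meet $C$. Hence $h(C)$ contains points $\gamma(t-a)$ and $\gamma(t+b)$ with $a,b\geq s$, and so $\int_CL\,d\h^1\geq s$. Now integrate over $s\in(0,r)$, using the coarea formula and $|\nabla d(x,h)|\leq L$.
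\end{proof}

\subsection{Functions of finite energy}
We do not distinguish a function on $X$ from its pull-back by $h$. Gradients, differentials, and unmarked integrals are taken on $M$. For open $V\subset X$, let $\A(V)$ consist of the functions that, near each point of $V$, are uniform limits of Lipschitz functions with bounded energy $\int|\nabla\,\cdot\,|^2$. The subscript $c$ indicates compact support. By Mazur's lemma and a partition of unity, each $f\in\A(V)$ is on compact sets a limit of Lipschitz functions, uniformly and in energy. The following properties follow.
\begin{enumerate}[label=(A\arabic*)]
\item\label{a1} Each $f\in\A$ is continuous, its pull-back is in $W^{1,2}_{\loc}$, and $\nabla f=0$ a.e.\ outside $\Omega$. Each point of $\Omega$ is a whole fiber of $h$.
\item\label{a2} Membership in $\A$ is local, and locally Lipschitz functions of finitely many members are members.
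\item\label{a3} $\A$ is closed under locally uniform limits with locally bounded energy.
\item\label{a4} For each compact $K\subset V$ there is $\chi\in\A_c(V)$ with $0\leq\chi\leq1$ and $\chi=1$ near $K$.
\end{enumerate}
We always choose Borel representatives of gradients that vanish outside $\Omega$.

\begin{lemma}\label{lemma:comparison}
Let $f\colon X\to Y$ be a homeomorphism of metric surfaces, and let $h$ and $h'=f\circ h$ be parametrizations with $J\leq Kl^2$ and $L'^2\leq K'J'$ a.e. Suppose that $\varphi\circ f\in\A(X)$ for every Lipschitz function $\varphi$ on $Y$. Then $\Mod\Gamma\leq KK'\Mod f(\Gamma)$ for every curve family $\Gamma$ in $X$.
\end{lemma}
\begin{proof}
For $\varphi\in\A(X)$ define $G_\varphi$ on $X$ by $G_\varphi\circ h=|\nabla\varphi|/l$ on $\Omega$ and $G_\varphi=0$ outside $h(\Omega)$. We claim that $G_\varphi$ is a weak upper gradient of $\varphi$.

Suppose first that $\varphi$ is Lipschitz. For a.e.\ $z\in G_j\cap\Omega$, the pointwise Lipschitz constant of $\varphi|_{h(G_j)}$ at $h(z)$ is at most $G_\varphi(h(z))$. By Lemma \ref{lemma:singular} and \eqref{eq:area}, for almost every arclength parametrized curve $\gamma$ and a.e.\ $t$, the point $\gamma(t)$ is such a point $h(z)$ and $t$ is a density point of $\gamma^{-1}(h(G_j))$. Hence $|(\varphi\circ\gamma)'(t)|\leq G_\varphi(\gamma(t))$. The general case follows by approximation and Fuglede's lemma, since $\int G_\varphi^2\,d\h^2\leq K\int|\nabla\varphi|^2$.

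Apply the claim to the functions $d(y_i,f)$, with $\{y_i\}$ dense in $Y$. It shows that $f$ has the weak upper gradient $G$ given by $G\circ h=L'/l$ on $\Omega$ and $G=0$ outside $h(\Omega)$. By \eqref{eq:area} we have $f_*(G^2\h^2)\leq KK'\h^2$. If $\rho$ is admissible for $f(\Gamma)$, then $(\rho\circ f)G$ is admissible for almost every curve of $\Gamma$, and the conclusion follows.
\end{proof}

\section{Harmonic functions}\label{section:harmonic}

A function $u\in\A(V)$ is \textit{harmonic} if $\int\nabla u\cdot\nabla\varphi=0$ for all $\varphi\in\A_c(V)$. Until Section \ref{section:proof_coordinates} we use only \ref{a1}--\ref{a4} and the topological properties of $h$.

If $f\in\A$ and $W$ is a union of components of $\{f>t\}$, then $(f-t)\one_W\in\A$. Indeed, $(f-t-\varepsilon)_+\one_W\in\A$ by \ref{a2}, and we apply \ref{a3}. Using such functions as test functions gives the \textit{maximum principle}: if $u$ is harmonic on a non-compact connected $V$, then no component of $\{u>t\}$ or $\{u<t\}$ is relatively compact in $V$. The same holds in $h^{-1}(V)$, since components correspond under $h$.

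\subsection{Periodic models}
A \textit{periodic model} consists of a proper cell-like map $h$ from $\C$ onto a topological plane $\widetilde X$, a lattice $\Lambda$ of translations that descend to $\widetilde X$, and a $\Lambda$-invariant class $\A$ with properties \ref{a1}--\ref{a4}. The action on $\widetilde X$ is free and properly discontinuous, so the quotient cylinders and tori inherit these properties.

\begin{lemma}\label{lemma:model}
Each point $x$ of a metric surface has a neighborhood that can be identified with an open subset of a periodic model, by a homeomorphism that preserves $\A$ and is covered by a conformal map of the parameter domains.
\end{lemma}
\begin{proof}
Let $V$ be a disk around $x$, and identify $h^{-1}(V)$ with the unit disk or with $\C$. Extend $h$ to a map from $\widehat\C$ onto $V\cup\{\infty\}$ by sending the complement to $\infty$. Choose four points $a_j\in\Omega\cap h^{-1}(V\setminus\{x\})$ and an elliptic function $\wp$ of order two with branch values $a_j$. Let $\Lambda$ be its lattice.

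Each fiber of $h$ is one of the points $a_j$ or has a simply connected neighborhood that avoids them. Hence the components of the fibers of $h\circ\wp$ form an upper semicontinuous decomposition of $\C$ into non-separating continua. By Moore's theorem \cite[Section 25]{Dav}, the quotient $\widetilde X$ is a plane. The induced map $\widetilde X\to V\cup\{\infty\}$ is a local homeomorphism into $V$ outside the discrete set $E$ lying over $\infty$ and the points $h(a_j)$.

Let $\A$ consist of the continuous functions whose pull-back to $\C$ is in $W^{1,2}_{\loc}$ and which, off $E$, are locally lifts of functions in the class $\A$ of $X$. Properties \ref{a1}--\ref{a3} are inherited. For \ref{a4}, use functions that are constant near each point of $E$.
\end{proof}

The next proof uses Lebesgue's straightening method. Continuity of certain energy minimizers on metric surfaces was proved in \cite{RR}.

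\begin{lemma}\label{lemma:dirichlet}
In a periodic model, let $f\in\A(\widetilde X)$ be such that $f(\cdot+\lambda)-f$ is an integer constant for each $\lambda\in\Lambda$. Let $K\subset\widetilde X$ be empty or the union of the translates of finitely many non-degenerate continua. Among all $u\in\A(\widetilde X)$ such that $u-f$ is periodic and vanishes on $K$, there is one with least energy per period cell. It is harmonic outside $K$.
\end{lemma}
\begin{proof}
Let $u_n$ be a minimizing sequence. Call an open set \textit{isolated} if it is relatively compact and misses $K$. For $t\in\frac1n\Z$, let $W_t$ be the union of the isolated components of $\{u_n>t\}$, and put
$$u_n'=u_n-\sum_t\min\{(u_n-t)\one_{W_t},1/n\}.$$
The sum is locally finite, because a given compact set lies in an unbounded component of $\{u_n>t\}$ once $t$ is sufficiently negative. We have replaced $u_n$ by a constant on each maximal isolated component. So $u_n'$ is a competitor with no more energy, and $\{u_n'>t\}=\{u_n>t\}\setminus W_t$ for $t\in\frac1n\Z$.

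Next treat the sublevel sets of $u_n'$ in the same way. This creates no isolated component of a superlevel set: a region that is raised above $t$ has its boundary in $\{u_n'>t\}$. We may therefore assume that $\{u_n>t\}$ and $\{u_n<t\}$ have no isolated components for $t\in\frac1n\Z$.

If a sufficiently small closed round disk $B\subset\C$ meets $h^{-1}(K)$, then so does $\partial B$. It follows that
$$\osc_Bu_n\leq\osc_{\partial B}u_n+2\osc_Bf+2/n.$$
By the Courant--Lebesgue lemma, each point is the center of a circle with radius in $(r,\sqrt r)$ on which $u_n$ oscillates by at most $C(\log\frac1r)^{-1/2}$. Thus a subsequence converges uniformly, after adding constants if $K$ is empty. By \ref{a3} and lower semicontinuity, the limit is a minimizer. Periodizing a test function shows that it is harmonic outside $K$.
\end{proof}

\subsection{Conjugate functions}
Let $u$ be harmonic on a disk $V$, and write $*du=-u_y\,dx+u_x\,dy$. A \textit{conjugate} of $u$ is a locally bounded Borel function $u^*$ on $V$ with the following property. For every $f\in\A(V)$ and a.e.\ $\tau$, on every rectifiable arc in $\{f\circ h=\tau\}$ the function $u^*$ is absolutely continuous and $du^*=*du$. Linear combinations of conjugates are conjugates of the corresponding combinations.

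\begin{prop}\label{prop:conjugate}
Every harmonic function on a disk has a conjugate.
\end{prop}

On reciprocal surfaces, Rajala \cite{Raj} built continuous conjugates from the level sets of $u$. We count flow lines instead. These are supplied by the superposition principle of Ambrosio--Trevisan.

\begin{theorem}[{\cite[Theorem 7.1]{AT}}]\label{theorem:superposition}
Let $\nu_t$, $t\in[a,b]$, be a weakly continuous family of probability measures on $\R^\N$, and let $c^i$, $i\in\N$, be Borel functions with $\iint|c^i|\,d\nu_t\,dt<\infty$. Suppose that $\frac d{dt}\int H\,d\nu_t=\int\sum_ic^i\partial_iH\,d\nu_t$ in the sense of distributions, for all bounded $C^1$ functions $H$ of finitely many variables with bounded derivatives. Then there is a random continuous curve $\gamma$ such that $\gamma(t)$ has law $\nu_t$ for each $t$ and, almost surely, each coordinate $\gamma^i$ is absolutely continuous with derivative $c^i(\gamma)$.
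\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:conjugate}]
Until the last step we assume that $\overline V$ is compact and that $u$ is harmonic near $\overline V$.

\smallskip
\textit{Step 1: Flow lines.} For $f\in\A$ put $c_f=\nabla u\cdot\nabla f/|\nabla u|^2$, with $c_f=0$ where $\nabla u=0$. By \ref{a1} we may regard $c_f$ as a Borel function on the surface. Let $f$ have compact support in the domain of $u$. Testing with $\zeta(u)f$, for smooth $\zeta$, and using the coarea formula, we get
\begin{equation}\label{eq:continuity}
\frac d{dt}\int_{\{u=t\}}f|\nabla u|\,d\h^1=\int_{\{u=t\}}c_f|\nabla u|\,d\h^1
\end{equation}
in the sense of distributions. The right side is integrable in $t$. Let $m_t$ be the restriction to $V$ of $h_*(|\nabla u|\h^1|_{\{u=t\}})$. Taking $f\geq0$ with $f=1$ on $V$, we see that the mass of $m_t$ is at most some constant $\mu>0$ for a.e.\ $t$.

Choose a sequence $f_i$ that is dense in $\A_c(V)$ for convergence both uniformly and in energy. It is dense in $C_0(V)$, and $(f_i)_i$ embeds the sphere $V\cup\{\infty\}$ in $\R^\N$, with $\infty$ going to $0$. Complete $m_t/\mu$ to a probability measure $\nu_t$ by adding an atom at $\infty$. For $H$ as in Theorem \ref{theorem:superposition}, the function $H((f_i)_i)-H(0)$ is in $\A_c(V)$. So \eqref{eq:continuity} shows that $\nu_t$ has a weakly continuous representative and satisfies the hypotheses of that theorem, with $c^i=c_{f_i}$ on $V$ and $c^i=0$ elsewhere. Take the time interval so large that $\nu_t$ is the atom at $\infty$ near its ends.

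The random curve stays in the compact set $V\cup\{\infty\}$. By Fubini's theorem and continuity, almost surely $u(\gamma(t))=t$ whenever $\gamma(t)\in V$. Its restrictions to the components of $\gamma^{-1}(V)$ are therefore properly embedded lines in $V$. Let $\Pi$ be $\mu$ times the expected counting measure on these lines. Then
\begin{equation}\label{eq:flow}
\iint k(\gamma(t))\,dt\,d\Pi(\gamma)=\int k|\nabla u|^2
\end{equation}
for Borel functions $k\geq0$ on $V$. For each $f\in\A_c(V)$ and $\Pi$-a.e.\ $\gamma$, the function $f\circ\gamma$ is absolutely continuous with derivative $c_f(\gamma)$. This holds for the $f_i$ and passes to the limit, because $\int|c_f-c_{f_i}||\nabla u|^2\leq\|\nabla u\|_2\|\nabla(f-f_i)\|_2$.

\smallskip
\textit{Step 2: A weak conjugate.} Let $D_\gamma$ be the component of $V\setminus\gamma$ to the left of $\gamma$. The condition $x\in D_\gamma$ is stable under small perturbations of $x$ and $\gamma$, so it is Borel. Fix $x_0\in V$ and define
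$$b(x)=\int\bigl(\one_{D_\gamma}(x)-\one_{D_\gamma}(x_0)\bigr)\,d\Pi(\gamma).$$
If $Q\subset V$ is a continuum, then $\one_{D_\gamma}$ is constant on $Q$ unless $\gamma$ meets $Q$. In that case any $\chi\in\A_c(V)$ with $\chi=1$ on $Q$ has variation at least $1$ along $\gamma$. So $b$ is well defined and
\begin{equation}\label{eq:osc}
\osc_Qb\leq\Pi\{\gamma:\gamma\cap Q\neq\emptyset\}\leq\int|\nabla u\cdot\nabla\chi|.
\end{equation}

Let $\varphi,f\in\A_c(V)$ and $T=(\varphi,f)$. For $\Pi$-a.e.\ $\gamma$, the curve $T\circ\gamma$ is a rectifiable loop based at $0$. Since $h$ has degree one, the degree of $T\circ h$ on $h^{-1}(D_\gamma)$ at a point off this loop is the winding number of the loop. The Jacobian of $T\circ h$ vanishes a.e.\ on the preimage of the loop. The degree formula for continuous $W^{1,2}$ maps and Green's formula give
$$\int_{h^{-1}(D_\gamma)}d\varphi\wedge df=\int_{\R^2}\wind(T\circ\gamma,q)\,dq=\int_\gamma\varphi\,df.$$
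Also $\int d\varphi\wedge df=0$. We integrate with respect to $\Pi$, which \eqref{eq:osc} permits, and use \eqref{eq:flow}. The result is $\int b\,d\varphi\wedge df=\int\varphi\nabla u\cdot\nabla f$, that is,
\begin{equation}\label{eq:weak}
\int(b\,d\varphi+\varphi\,{*du})\wedge df=0.
\end{equation}

\smallskip
\textit{Step 3: Level sets.} It suffices to check the definition of a conjugate for $f\in\A_c(V)$. Let $\Sigma_\tau=\{f\circ h=\tau\}$, and define a measure on $V$ by
$$\kappa_\tau(E)=\int\#\{t:\gamma(t)\in E,\ f(\gamma(t))=\tau\}\,d\Pi(\gamma).$$
For Borel $\zeta,k\geq0$, the one-dimensional area formula and \eqref{eq:flow} give
$$\int\zeta(\tau)\int k\,d\kappa_\tau\,d\tau=\int\zeta(f)k|\nabla u\cdot\nabla f|\leq\int\zeta(\tau)\int_{\Sigma_\tau}k|\nabla u|\,d\h^1d\tau.$$
Hence $\kappa_\tau\leq h_*(|\nabla u|\h^1|_{\Sigma_\tau})$ for a.e.\ $\tau$. By \eqref{eq:osc} and \ref{a1}, every arc $\alpha\subset\Sigma_\tau$ then satisfies
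$$\osc_\alpha b\leq\kappa_\tau(h(\alpha))\leq\int_\alpha|\nabla u|\,d\h^1<\infty.$$
So $b$ is absolutely continuous on these arcs, with $|db|\leq|\nabla u|\,ds$.

Replace $\varphi$ by $\zeta(f)f_i$ in \eqref{eq:weak} and use \eqref{eq:coarea}. For a.e.\ $\tau$ and all $i$ we get $\int_{\Sigma_\tau}(b\,df_i+f_i\,{*du})=0$. Integration by parts on each level curve turns this into $\int_{\Sigma_\tau}f_i(*du-db)=0$. The finite signed measure $*du-db$ on $\Sigma_\tau$ thus has zero push-forward under $h$. It is concentrated on $\Omega$, where $h$ is injective, so it vanishes. Hence $db=*du$ on the level curves. Any other rectifiable arc in $\Sigma_\tau$ is covered by these up to length zero, and the identity follows on it by differentiating at density points.

\smallskip
\textit{Step 4: Exhaustion.} In general, exhaust $V$ by relatively compact disks containing $x_0$. The resulting conjugates $b_n$ are locally uniformly bounded by \eqref{eq:osc}. By Mazur's lemma, suitable convex combinations of their tails converge a.e.\ in $h^{-1}(V)$. Let $u^*$ be the upper limit of these combinations. For a.e.\ $\tau$ they converge $\h^1$-a.e.\ on $\Sigma_\tau$. On each arc of $\Sigma_\tau$ they are eventually primitives of $*du$, so they converge on the whole arc to a primitive.
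\end{proof}

\section{Harmonic coordinates}

\subsection{A separation estimate}
Let $u$ be harmonic on a disk $V$, let $u^*$ be a conjugate, and put $F=(u,u^*)$. We use coordinates $(t,s)$ in the target. For $\chi,f\in\A_c(V)$ and $\zeta\in C^\infty(\R^2)$, the function $\chi\zeta(F)$ is absolutely continuous on the level curves of $f$ at a.e.\ height. Since these curves are closed, \eqref{eq:coarea} gives
$$\int\bigl(\zeta(F)\,d\chi+\chi\zeta_t(F)\,du+\chi\zeta_s(F)\,{*du}\bigr)\wedge df=0.$$
We use two special cases. In the first, $f=u$ near the support of $\chi$. In the second, the pair $(\chi,f)$ is replaced by $(\chi',\chi)$, where $\chi'=1$ near the support of $\chi$. They read
\begin{align}
\int\chi\zeta_s(F)|\nabla u|^2&=\int\zeta(F)\,d\chi\wedge du,\label{eq:ds}\\
\int\zeta_t(F)\,du\wedge d\chi&=\int\zeta_s(F)\nabla u\cdot\nabla\chi.\notag
\end{align}
Given a smooth $\xi$, choose $\zeta$ with $\zeta_s=\xi$. Apply the first identity to $\zeta_t$ and the second to $\zeta$. This gives
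\begin{equation}\label{eq:dt}
\int\chi\xi_t(F)|\nabla u|^2=-\int\xi(F)\nabla u\cdot\nabla\chi.
\end{equation}

\begin{lemma}\label{lemma:separation}
Let $W\subset V$ be open, $\chi\in\A_c(W)$, and $f_0,f_1\in\A_c(V)$. Let $O\subset\R^2$ be the largest open set on which $F_*(\one_W|\nabla u|^2dA)$ is at most Lebesgue measure. Then the following holds for all heights outside a null set. For $j=0,1$, let $C_j\subset h^{-1}(W)$ be a level curve of $f_j$ on which $\chi=j$. If $B(a,R)\subset O$ and both curves $F(C_j)$ meet $B(a,r)$ and leave $B(a,R)$, then
$$\log\frac Rr\leq2\pi\int|\nabla\chi|^2.$$
\end{lemma}
\begin{proof}
For a.e.\ $t$, the set $\{u\circ h=t\}$ is covered up to length zero by countably many arcs on which $|du^*|=|\nabla u|\,ds$. By the coarea formula and the area formula on these arcs, the measure $F_*(k|\nabla u|^2dA)$ has a density, whose value at $(t,s)$ is the sum of $k$ over the points of these arcs at which $u^*=s$. Taking $k=\one_W$, we see that for a.e.\ $(t,s)\in O$ at most one such point lies over $W$. Let $\widetilde\chi$ be the density for $k=\chi$. It follows that
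\begin{equation}\label{eq:trace}
\widetilde\chi\circ F=\chi\quad\text{a.e.\ on } h^{-1}(W)\cap F^{-1}(O)\cap\{\nabla u\neq0\}.
\end{equation}
By \eqref{eq:ds} and \eqref{eq:dt}, each smooth vector field $\xi$ with compact support in $O$ satisfies
$$\Bigl|\int_O\widetilde\chi\operatorname{div}\xi\Bigr|\leq\int|\xi(F)||\nabla u||\nabla\chi|\leq\|\xi\|_2\|\nabla\chi\|_2.$$
So $\widetilde\chi\in W^{1,2}(O)$ and $\|\nabla\widetilde\chi\|_2\leq\|\nabla\chi\|_2$. We take its precise representative, which does not affect \eqref{eq:trace}.

For a.e.\ height, $C_j$ meets the exceptional set of \eqref{eq:trace} in length zero, and $F$ is absolutely continuous on $C_j$ with speed $|\nabla u|$. Hence $\widetilde\chi=j$ at $\h^1$-a.e.\ point of $F(C_j)\cap O$. On a.e.\ circle about $a$ with radius $\varrho\in(r,R)$, the function $\widetilde\chi$ is therefore absolutely continuous and takes both values $0$ and $1$. The integral of $|\nabla\widetilde\chi|^2$ over such a circle is at least $1/(2\pi\varrho)$. Integration in $\varrho$ completes the proof.
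\end{proof}

\begin{lemma}\label{lemma:curves}
Let $I_0,I_1$ be disjoint arcs in a disk $W$, and let $x_j$ be an endpoint of $I_j$. There is $\chi\in\A_c(W)$ with the following property. Given neighborhoods $U_j$ of $x_j$, there are $f_j\in\A_c(W)$ such that, at a.e.\ height in $(0,1)$, some level curve $C_j$ of $f_j$ surrounds $h^{-1}(I_j)$, meets $h^{-1}(U_j)$, and lies in $\{\chi=j\}$.
\end{lemma}
\begin{proof}
Take $\chi=j$ near $I_j$. By the Schoenflies theorem there is a proper ray $R_j$ in $W$ that starts at $x_j$ and otherwise misses $I_j$. Take $f_j=1$ on $I_j$, with support so close to $I_j$ that it lies in $\{\chi=j\}$ and meets $R_j$ only in $U_j$. By Section \ref{section:level}, some level curve surrounds the continuum $h^{-1}(I_j)$. It must meet the connected set $h^{-1}(R_j)$.
\end{proof}

\subsection{Coordinates on a periodic model}
Fix a periodic model and an isomorphism $\ell\colon\Lambda\to\Z^2$. There is $\beta\in\A_c(\widetilde X)$ whose translates sum to $1$. Apply Lemma \ref{lemma:dirichlet} with $K=\emptyset$ to the components of $\sum_\lambda\ell(\lambda)\beta(\cdot-\lambda)$. We obtain a map $\Phi\colon\widetilde X\to\R^2$ with harmonic components and
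$$\Phi(x+\lambda)=\Phi(x)+\ell(\lambda).$$
It is proper, since $\Phi\circ h$ differs from a linear isomorphism by a bounded map. It is unique up to a constant, since periodic harmonic functions have zero energy. Let $\Phi^*$ be a pair of conjugates. For unit vectors $e$ set
$$u_e=e\cdot\Phi,\qquad F_e=(e\cdot\Phi,\,e\cdot\Phi^*).$$
We call $e$ \textit{rational} if it is parallel to an integer vector.

\begin{lemma}\label{lemma:multiplicity}
If $e$ is rational, then $(F_e)_*(|\nabla u_e|^2dA)$ is at most Lebesgue measure.
\end{lemma}
\begin{proof}
The function $u_e$ descends to a cylinder $\C/\Z\lambda\cong\C\setminus\{0\}$ and tends to $-\infty$ and $+\infty$ at its two ends. Section \ref{section:level} applies to its truncations. By the maximum principle, the complement of each level set has exactly two components, one for each end. So at a.e.\ height there is a single level curve, and it separates the ends. Its preimage in $\C$ is a single line, along which $e\cdot\Phi^*$ is monotone with speed $|\nabla u_e|$. The coarea formula gives the claim.
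\end{proof}

\begin{prop}\label{prop:injective}
The map $\Phi\colon\widetilde X\to\R^2$ is a homeomorphism.
\end{prop}
\begin{proof}
By properness and invariance of domain, it suffices to prove injectivity. Suppose that $\Phi(x_0)=\Phi(x_1)$ with $x_0\neq x_1$. Choose disjoint arcs $I_j$ starting at $x_j$ such that $\osc_{I_j}u_e\geq3$ for all $e$. For this, let each arc pass through three points whose images form a large, nearly equilateral triangle. Let $\chi$ be given by Lemma \ref{lemma:curves}, with $W=\widetilde X$.

Let $\varepsilon>0$. That lemma provides level curves $C_j$ and points $z_j\in C_j$ with $|\Phi(z_0)-\Phi(z_1)|<\varepsilon$. We choose the heights so that Lemma \ref{lemma:separation} applies to $F_e$ for every rational $e$. By the maximum principle, $\osc_{C_j}u_e\geq3$.

Some unit vector is orthogonal to $\Phi^*(z_0)-\Phi^*(z_1)$. For a rational $e$ close to it we have $|F_e(z_0)-F_e(z_1)|<2\varepsilon$. By Lemma \ref{lemma:multiplicity}, we may use Lemma \ref{lemma:separation} with $O=\R^2$, $a=F_e(z_1)$, $r=2\varepsilon$, and $R=1$. It gives $\log\frac1{2\varepsilon}\leq2\pi\int|\nabla\chi|^2$. Since $\chi$ does not depend on $\varepsilon$, this is a contradiction.
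\end{proof}

We now identify $\widetilde X$ with $\R^2$ by means of $\Phi$. In the next two statements, the word Lipschitz refers to the Euclidean metric. Locally Lipschitz functions belong to $\A$ by \ref{a2}.

\begin{prop}\label{prop:lipschitz}
Every harmonic function on an open subset of $\widetilde X$ is locally Lipschitz.
\end{prop}
\begin{proof}
Let $B_k=B(p_0,k\varrho)$, and let $g$ be harmonic on $B_4$ with conjugate $g^*$. Fix $m>0$ with $|(g,g^*)|\leq m$ on $\overline B_3$, and fix $\chi_0\in\A_c(B_2)$ with $\chi_0=1$ on $B_1$. Put
$$c=\frac\varrho3\exp\Bigl(-2\pi\int|\nabla\chi_0|^2\Bigr),\qquad A=\frac{10m}c.$$
We show that $g$ is $A$-Lipschitz on $B_1$.

Let $\eta(p)=\min\{1,(3-|p-p_0|/\varrho)_+\}$. For $\tau\in(0,1)$, the set $\{\eta\circ h=\tau\}$ is the preimage of a circle in $B_3\setminus\overline B_2$, so its complement has two components. For a.e.\ $\tau$ it therefore has a single level curve $C^\tau$. Consider the countably many harmonic functions and maps
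$$u=u_e+\alpha g,\qquad F=F_e+\alpha(g,g^*),$$
where $e$ and $\alpha$ are rational and $|\alpha|\leq2/A$. They satisfy $|F-F_e|\leq c/5$ on $\overline B_3$. For $\xi\in C_c^\infty(\R^2)$, take $\zeta$ with $\zeta_s=\xi$. Then \eqref{eq:ds}, \eqref{eq:coarea}, and Green's formula give
\begin{equation}\label{eq:winding}
\begin{split}
\int\eta\,\xi(F)|\nabla u|^2&=-\int_0^1\int_{C^\tau}\zeta(F)\,du\,d\tau\\
&=\int_0^1\int_{\R^2}\xi(w)\wind(F\circ C^\tau,w)\,dw\,d\tau.
\end{split}
\end{equation}

Suppose that $|g(x_0)-g(x_1)|>A|x_0-x_1|$ for some $x_0,x_1\in B_1$. Choose disjoint arcs $I_j\subset B_1$ starting at $x_j$ with $\osc_{I_j}u_e\geq\varrho$ for all $e$. Lemma \ref{lemma:curves}, with $W=B_1$, gives a function $\chi$, level curves $C_j$, and points $z_j\in C_j$ such that
\begin{equation}\label{eq:steep}
|g(z_0)-g(z_1)|>A|\Phi(z_0)-\Phi(z_1)|.
\end{equation}
We choose the heights outside the countably many null sets that arise from Lemma \ref{lemma:separation} below.

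By the maximum principle, the images under $F_e$ of $C_0$, $C_1$, and $C^\tau$ have diameter at least $\varrho$. Apply Lemma \ref{lemma:separation} on $\widetilde X$ to $F_e$, $\chi_0$, and the curves $C^\tau$ and $C_1$, with $R=\varrho/3$. We find that
$$\dist(F_e(C_1),F_e(C^\tau))\geq c\quad\text{for all rational $e$ and a.e.\ }\tau.$$
So the disk $D=B(F(z_1),c/5)$ has distance at least $3c/5$ from $F_e(C^\tau)$. Hence $F\circ C^\tau$ and $F_e\circ C^\tau$ have the same winding number about each point of $D$. For $\xi\geq0$ supported in $D$, formula \eqref{eq:winding} and Lemma \ref{lemma:multiplicity} give
$$\int\one_{B_1}\xi(F)|\nabla u|^2\leq\int\eta\,\xi(F)|\nabla u|^2=\int\eta\,\xi(F_e)|\nabla u_e|^2\leq\int_{\R^2}\xi.$$
Thus $D$ lies in the set $O$ of Lemma \ref{lemma:separation} for $F$ and $W=B_1$. Both curves $F(C_j)$ leave $D$, since their diameters are at least $\varrho-2c/5>2c/5$. The lemma yields
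\begin{equation}\label{eq:apart}
|F(z_0)-F(z_1)|\geq\frac c5\exp\Bigl(-2\pi\int|\nabla\chi|^2\Bigr)>0.
\end{equation}
By continuity in the parameters, \eqref{eq:apart} holds for all unit vectors $e$ and all $|\alpha|\leq1/A$.

On the other hand, consider the condition that both $e\cdot\Phi+\alpha g$ and $e\cdot\Phi^*+\alpha g^*$ take equal values at $z_0$ and $z_1$. It consists of two linear equations in $(e,\alpha)\in\R^3$, so it has a non-zero solution. By \eqref{eq:steep}, this solution has $e\neq0$ and $|\alpha|\leq|e|/A$. Dividing by $|e|$, we contradict \eqref{eq:apart}.
\end{proof}

\begin{prop}\label{prop:density}
Every periodic $f\in\A(\widetilde X)$ is a limit of periodic Lipschitz functions, uniformly and in energy per period cell.
\end{prop}
\begin{proof}
We work on the torus $\R^2/\Z^2$ and may assume that $f$ vanishes somewhere. For $\delta>0$, let $\theta$ be the non-decreasing $3$-Lipschitz function equal to $k\delta$ on $[k\delta-\delta/3,k\delta+\delta/3]$ for each $k\in\Z$. Take a grid of closed squares on each of which $f$ oscillates by less than $\delta/3$. Let $K$ be the union of the squares that meet $f^{-1}(\delta\Z)$. Let $u$ be the minimizer from Lemma \ref{lemma:dirichlet} that equals $\theta\circ f$ on $K$.

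On each component of the complement of $K$, the values of $f$ lie in one interval $(k\delta,(k+1)\delta)$, and the boundary values of $u$ are endpoints of that interval. The maximum principle gives $|u-f|\leq\delta$. Since $u\in\delta\Z$ on $K$, the function $\theta\circ u$ is locally constant near $K$. It is locally Lipschitz outside $K$ by Proposition \ref{prop:lipschitz}. So $\theta\circ u$ is Lipschitz, lies within $2\delta$ of $f$, and has at most $81$ times the energy of $f$. Let $\delta\to0$ and apply Mazur's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:coordinates}}\label{section:proof_coordinates}
Lemma \ref{lemma:model} and Propositions \ref{prop:injective} and \ref{prop:lipschitz} give the charts and (i). For (ii), a partition of unity reduces us to a function supported in a small chart. We periodize it in the model, apply Proposition \ref{prop:density}, and multiply by a Lipschitz cutoff.

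For (iii), let $P=\Phi\circ h$. By (ii), the gradient of each function in $\A$ lies a.e.\ in the span of the gradients of the two components of $P$. At a.e.\ point of $\Omega$ the seminorm $N_z$ is a norm, so the gradients of the functions $d(x_i,\cdot)$ span $\R^2$. Hence $DP$ is invertible a.e.\ on $\Omega$, and it vanishes elsewhere. Since $P$ is proper of degree $\pm1$, it pushes $\det DP\,dA$ forward to plus or minus Lebesgue measure. As $P$ is injective on $\Omega$, it pushes $|\det DP|\,dA$ to Lebesgue measure. So the formula
\begin{equation}\label{eq:sigma}
\sigma\circ P=\frac{DP\,DP^T}{|\det DP|}\quad\text{on }\Omega
\end{equation}
defines a.e.\ a field $\sigma\in L^1_{\loc}$ of symmetric positive matrices of determinant $1$. The energy of a Lipschitz function $\varphi$ of $\Phi$ is $\int\sigma\nabla\varphi\cdot\nabla\varphi$. Harmonicity of $\Phi$ says that $\operatorname{div}\sigma=0$. On a disk, a symmetric divergence-free field is the cofactor matrix of a distributional Hessian $D^2\psi$. This Hessian is locally integrable, positive, and of determinant $1$, which proves (iii).\qed

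\section{Surfaces in Euclidean space}\label{section:embedding}

\subsection{Corrugations}
Let $S$ be a connected smooth surface with a smooth area measure. An \textit{integrable conformal structure} on $S$ is a measurable Riemannian metric with that area measure for which smooth $1$-forms are locally square integrable. In a chart we then have $\int|\xi|^2=\int\sigma\xi\cdot\xi\,dp$, with $\sigma\in L^1_{\loc}$ and $\det\sigma=1$. In this subsection norms and energy refer to such a structure, and integrals are over $S$.

For a map $\iota\colon S\to\R^N$, let $s_1\geq s_2$ be the singular values of $d\iota$. The \textit{defect} $\Delta(\iota)=s_1^2-s_2^2$ vanishes exactly where $d\iota$ is conformal. At each point it is a seminorm of the first fundamental form $d\iota\cdot d\iota$.

\begin{lemma}\label{lemma:corrugation}
Let $\iota\colon S\to\R^N$, $N\geq3$, be a smooth embedding, $K\subset S$ compact, and $\varepsilon>0$. There is $A\geq1$ such that, for every compact $T\subset S$ of area zero and every $\delta\in(0,1)$, some smooth embedding $\iota'$ has the following properties.
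\begin{enumerate}[\upshape(a)]
\item $\iota'=\iota$ on $T$, $|\iota'-\iota|\leq\delta$, and $|d\iota'(v)|\leq A|d\iota(v)|$ for all tangent vectors $v$.
\item $|\iota'(p)-\iota'(q)|\geq(1-\delta)|\iota(p)-\iota(q)|$ for all $p,q\in S$.
\item $\int_K\Delta(\iota')<\varepsilon$ and $\bigl\||d\iota'-d\iota|-\one_K\Delta(\iota)^{1/2}\bigr\|_2<\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Raising the smaller eigenvalue to the larger one, we find a measurable $1$-form $\xi$ such that $d\iota\cdot d\iota+\xi\otimes\xi$ is conformal and $|\xi|^2=\Delta(\iota)$. Since $\sigma\in L^1_{\loc}$, we can approximate $\one_K\xi$ in $L^2$ by a form $\xi'$ that is constant on each of finitely many disjoint closed coordinate squares and zero elsewhere. We do this so closely that $\|\xi'-\one_K\xi\|_2<\varepsilon/2$ and the defect of $d\iota\cdot d\iota+\xi'\otimes\xi'$ has integral less than $\varepsilon/2$ over $K$.

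On each square choose a smooth unit normal field $\nu$ and a smooth cutoff $0\leq\beta\leq1$, supported in the interior and away from $T$, that equals $1$ outside a set of small area. Let $\theta$ be a smooth periodic function with $|\theta'|\leq1$, and with $|\theta'|=1$ outside a small part of each period. Put $\iota'=\iota+w$, where
$$w(p)=k^{-1}\beta(p)\,\theta(k\,\xi'\cdot p)\,\nu(p)$$
on the squares and $w=0$ elsewhere. As $k\to\infty$ we have, uniformly in coordinates,
\begin{align*}
dw&=\beta\theta'\,\nu\otimes\xi'+O(1/k),\\
d\iota'\cdot d\iota'&=d\iota\cdot d\iota+(\beta\theta')^2\,\xi'\otimes\xi'+O(1/k).
\end{align*}
For large $k$ this gives (a), with $A$ depending only on $\iota$ and $\xi'$. It also gives (c), because $\sigma$ is integrable on the squares and $|\beta\theta'|\xi'=\xi'$ outside a set of arbitrarily small area.

Since $\iota$ is a smooth embedding, there is $C$ with $|\nu(p)\cdot(\iota(p)-\iota(q))|\leq C|\iota(p)-\iota(q)|^2$ for all $p$ in the squares and all $q\in S$. Therefore
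$$(\iota'(p)-\iota'(q))\cdot(\iota(p)-\iota(q))\geq(1-2C\|w\|_\infty)|\iota(p)-\iota(q)|^2$$
for all $p,q\in S$. For large $k$ this gives (b), and (b) implies that $\iota'$ is a smooth embedding.
\end{proof}

The constant $A$ is chosen before $T$. This allows us to leave a fine network of curves untouched at each step, and these networks will control the length metric of the limit.

\begin{prop}\label{prop:embedding}
Let $S$ carry an integrable conformal structure, and let $\iota_0\colon S\to\R^N$, $N\geq3$, be a smooth embedding. There are smooth maps $\iota_n$ that converge, uniformly and locally in energy, to a topological embedding $\iota$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item The map $\iota_0\circ\iota^{-1}$ is Lipschitz, and $d\iota$ is conformal a.e.
\item The length metric $d$ of $\iota(S)$ is finite and induces the Euclidean topology.
\item $\h^2_d(\iota(E))\leq\frac12\int_E|d\iota|^2$ for every Borel set $E\subset S$.
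\end{enumerate}
\end{prop}
\begin{proof}
Let $K_n$ be an increasing sequence of compact sets whose interiors cover $S$. Let $E_j$, $j\in\N$, be compact sets such that every open set is an increasing union of some of them. Suppose that $\iota_n$ has been constructed, and let $d_n$ be the length metric that it induces on $S$. Let $A_n$ be the constant of Lemma \ref{lemma:corrugation} for $\iota_n$, $K_n$, and $\varepsilon=4^{-n}$.

Cover each $E_j\subset K_n$, $j\leq n$, by finitely many of its subsets, with $d_n$-diameters $r_i$ that satisfy
\begin{equation}\label{eq:cover}
r_i<2^{-n},\qquad\frac\pi4\sum_ir_i^2<\h^2_{d_n}(E_j)+2^{-n}.
\end{equation}
Choose $0<\delta_n\leq\delta_{n-1}/2$, with $\delta_0\leq1/4$, so small that \eqref{eq:cover} persists when each $r_i$ is increased by $11\delta_n$. Choose a finite set $P_n\supset P_{n-1}$ that is $\delta_n/A_n$-dense in $K_n$ for $d_n$. Let $T_n\supset T_{n-1}$ be a finite union of smooth curves in which any $p,q\in P_n$ are joined by a curve of $d_n$-length less than $d_n(p,q)+\delta_n$. Let $\iota_{n+1}$ be given by Lemma \ref{lemma:corrugation} for $T_n$ and $\delta_n$.

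By (a) and (b), the maps $\iota_n$ converge uniformly to a map $\iota$ with $|\iota(p)-\iota(q)|\geq\frac12|\iota_0(p)-\iota_0(q)|$. By (c), for $n>j$ we have
$$\|d\iota_{n+1}-d\iota_n\|_{L^2(K_j)}\leq\Bigl(\int_{K_j}\Delta(\iota_n)\Bigr)^{1/2}+4^{-n}\leq2^{1-n}+4^{-n}.$$
So the maps converge locally in energy, and $\Delta(\iota)=0$ a.e. This proves (i).

We regard $d$ as a metric on $S$. Note that $\iota=\iota_m$ on $T_m$. Let $p\in K_n$, and for $m\geq n$ choose $p_m\in P_m$ with $d_m(p,p_m)\leq\delta_m/A_m$. Since $d_{m+1}\leq A_md_m$, we have $d_{m+1}(p_m,p_{m+1})\leq\delta_m+\delta_{m+1}$. Thus $\iota(p_m)$ and $\iota(p_{m+1})$ are joined in $\iota(T_{m+1})$ by a curve of length at most $2\delta_m$. As $\iota(p_m)\to\iota(p)$, concatenation gives $d(p,p_n)\leq4\delta_n$. Using also the curves of $T_n$, we obtain
$$d(p,q)\leq d_n(p,q)+11\delta_n\quad\text{for }p,q\in K_n.$$
Together with $d(p,q)\geq|\iota(p)-\iota(q)|$, this proves (ii). Together with \eqref{eq:cover}, it gives
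$$\h^2_d(E_j)\leq\liminf_{n\to\infty}\h^2_{d_n}(E_j)\leq\lim_{n\to\infty}\frac12\int_{E_j}|d\iota_n|^2=\frac12\int_{E_j}|d\iota|^2.$$
Now (iii) follows for open sets, and hence for Borel sets.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:main}}
Theorem \ref{theorem:coordinates} makes $X$ a Lipschitz manifold. Homeomorphic Lipschitz surfaces are locally bi-Lipschitz homeomorphic \cite[Section 4]{TV}, so this atlas is compatible with a smooth structure. Call the smooth surface $S$. It embeds smoothly in $\R^3$ if it is orientable, and in $\R^4$ in any case.

The fields \eqref{eq:sigma} define an integrable conformal structure on $S$. The derivative of $h\colon M\to S$ is conformal for this structure on $\Omega$ and zero elsewhere, and the energy of a smooth function is the same on $S$ and on $M$. By Theorem \ref{theorem:coordinates}(ii) and mollification, each function in $\A(X)$ is locally a uniform limit of smooth functions with bounded energy.

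Let $f=\iota$ be given by Proposition \ref{prop:embedding}, and let $Y=f(X)$ carry the Euclidean metric. Since $\h^2\leq\h^2_d$, both $Y$ and $(Y,d)$ are metric surfaces. The components of $f$ are in $\A(X)$ by \ref{a3}. The chain rule for $\iota_n\circ h$ passes to the limit, so $h'=f\circ h$ is a conformal parametrization of $Y$. Lipschitz functions on $Y$ extend to $\R^N$, so they pull back to $\A(X)$ by \ref{a2}. Lemma \ref{lemma:comparison} and \eqref{eq:normal} give $\Mod\Gamma\leq\frac\pi2\Mod f(\Gamma)$.

Conversely, smooth functions on $S$ are locally Lipschitz on $Y$ by Proposition \ref{prop:embedding}(i). Apply \ref{a3} to the class $\A(Y)$ defined by $h'$. It shows that $\varphi\circ f^{-1}\in\A(Y)$ for all $\varphi\in\A(X)$, and in particular for all Lipschitz functions on $X$. Lemma \ref{lemma:comparison}, applied to $f^{-1}$, gives $\Mod f(\Gamma)\leq\frac4\pi\Mod\Gamma$.

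It remains to compare the two metrics on $Y$. They give the same lengths of curves. So $h'$, as a map into $(Y,d)$, has the same weak upper gradient $L'$. Its metric derivative is thus at most $L'|\cdot|$, and it is at least $L'|\cdot|$ because $d$ dominates the Euclidean metric. Hence $h'$ is a parametrization of $(Y,d)$ with the same Jacobian. Choose a common set $\Omega'$ for the two metrics. By \eqref{eq:area}, the measures $\h^2$ and $\h^2_d$ agree on $h'(\Omega')$. If $\rho$ is admissible for a family $\Gamma'$ in $Y$, then Lemma \ref{lemma:singular}, applied to $(Y,d)$, gives
$$\Mod_d\Gamma'\leq\int_{h'(\Omega')}\rho^2\,d\h^2_d\leq\int_Y\rho^2\,d\h^2.$$
So $\Mod_d\Gamma'\leq\Mod\Gamma'$. The reverse inequality follows from $\h^2\leq\h^2_d$.\qed

\section{Conformal classes of tori}

We first check that our constructions do not depend on the parametrization. We write $g_\varphi$ for the minimal weak upper gradient of $\varphi$.

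\begin{lemma}\label{lemma:intrinsic}
Let $Y\subset\R^3$ be a compact metric surface with a conformal parametrization $h$. Then $\A(Y)=C(Y)\cap N^{1,2}(Y)$, and $h_*(|\nabla\varphi|^2dA)=g_\varphi^2\,\h^2$ for all $\varphi\in\A(Y)$.
\end{lemma}
\begin{proof}
Here $J=L^2=l^2$. The proof of Lemma \ref{lemma:comparison} shows that each $\varphi\in\A(Y)$ is in $N^{1,2}(Y)$, with $g_\varphi^2\h^2\leq h_*(|\nabla\varphi|^2dA)$. By \eqref{eq:area} we have $\Mod\Gamma\leq\Mod h(\Gamma)$ for all $\Gamma$. Hence $(g_\varphi\circ h)L$ is a weak upper gradient of $\varphi\circ h$, which gives the reverse inequality.

Now let $\varphi\geq0$ be continuous and in $N^{1,2}(Y)$, and let $\delta>0$. By \cite[Theorem 1.1]{EP}, the capacity between two disjoint closed sets in $Y$ can be computed with Lipschitz functions. So for each integer $k$ with $0\leq k\delta\leq\max\varphi$ there is a Lipschitz function $\varphi_k\colon Y\to[0,1]$ that is $0$ on $\{\varphi\leq k\delta\}$, is $1$ on $\{\varphi\geq(k+1)\delta\}$, and has energy at most
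$$1+\delta^{-2}\int_{\{k\delta<\varphi<(k+1)\delta\}}g_\varphi^2\,d\h^2.$$
The gradients of the $\varphi_k$ live on disjoint sets. As $\delta\to0$, the functions $\delta\sum_k\varphi_k$ therefore converge uniformly to $\varphi$ with bounded energy. Thus $\varphi\in\A(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:tori}]
Let $Y\subset\R^3$ be a torus of finite area. A conformal parametrization $h$ of $Y$ lifts to a periodic model on the universal cover. Proposition \ref{prop:injective} gives a harmonic homeomorphism $\Phi\colon Y\to\R^2/\Z^2$, unique up to $GL_2(\Z)\ltimes\R^2$. As in Section \ref{section:proof_coordinates}, it determines a periodic field $\sigma=\cof D^2\psi$, and so a function $\psi$ up to the stated equivalence.

By \cite[Theorem 1.1]{Wil}, a conformal map $f\colon Y\to Y'$ has a weak upper gradient $G$ with $f_*(G^2\h^2)\leq\h^2$, and so does its inverse. Hence it preserves $N^{1,2}$ and the measures $g_\varphi^2\h^2$. By Lemma \ref{lemma:intrinsic}, the class of $\psi$ depends only on the conformal class of $Y$.

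Suppose that $Y$ and $Y'$ have the same field $\sigma$, and let $f=\Phi'^{-1}\circ\Phi$. By Proposition \ref{prop:density}, both $\A(Y)$ and $\A(Y')$ correspond to the closure of the Lipschitz functions on $\R^2/\Z^2$, uniformly and in $\sigma$-energy. The components of $\Phi'^{-1}$ belong to this closure. Its derivative is conformal for $\sigma$, by \eqref{eq:sigma} and the conformality of the parametrization of $Y'$. Hence $f\circ h$ is a conformal parametrization of $Y'$. Lemma \ref{lemma:comparison}, applied to $f$ and to $f^{-1}$, shows that $f$ is conformal.

Finally, let $\psi$ be given. Then $\sigma=\cof D^2\psi$ is an integrable conformal structure on $S=\R^2/\Z^2$. Let $Y=\iota(S)\subset\R^3$ be given by Proposition \ref{prop:embedding}, let $h$ be a conformal parametrization of $Y$, and put $P=\iota^{-1}\circ h$. Since $\iota^{-1}$ is Lipschitz, $P$ is a $W^{1,2}$ map with $DP=0$ outside $\Omega$. By Proposition \ref{prop:embedding}(iii) and \eqref{eq:area}, preimages under $P$ of null sets meet $\Omega$ in null sets. The map $\iota$ is in $W^{1,1}$, so it is Lipschitz on countably many sets that cover almost all of $S$. It follows that $Dh=(D\iota\circ P)DP$ a.e.\ on $\Omega$. There $Dh$ is conformal of rank two and $D\iota$ is conformal for $\sigma$, so \eqref{eq:sigma} holds for the given field $\sigma$. As in Section \ref{section:proof_coordinates}, each Lipschitz function $\varphi$ on $S$ has energy $\int\sigma\nabla\varphi\cdot\nabla\varphi$ on $Y$.

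If $H$ is Lipschitz on $\R^3$, the Lipschitz functions $H\circ\iota_n$ on $S$ converge uniformly to $H\circ\iota$ with bounded energy. Hence Lipschitz functions on $S$ are dense in $\A(Y)$. Since $\operatorname{div}\sigma=0$, the map $\iota^{-1}$ is harmonic. So we may take $\Phi=\iota^{-1}$, and the invariant of $Y$ is $\psi$.
\end{proof}

\end{document}
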